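\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{assumption}{Assumption}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\GG}{\mathcal G}
\newcommand{\WW}{\mathcal W}
\newcommand{\HH}{\mathcal H}
\newcommand{\XX}{\mathcal X}
\newcommand{\TT}{\mathcal T}
\newcommand{\OO}{\mathcal O}
\newcommand{\NN}{\mathcal N}
\newcommand{\RR}{\mathcal R}
\newcommand{\en}{\mathfrak e}
\newcommand{\ve}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\ome}{\omega}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Asymptotic stability on starlike graphs]{Asymptotic stability of ground states for the NLS equation on starlike graphs with generic potentials}
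\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the focusing nonlinear Schr\"odinger equation with nonlinearity $|\Psi|^{2\mu}\Psi$, $1/2\le\mu<2$, on a graph made of a compact core and finitely many half-lines, with $\delta$ interactions and an external potential. We prove that, for every value of the mass and for an open and dense set of potentials, the ground state, whenever it exists, is unique up to a phase and asymptotically stable in the energy space. No smallness, symmetry or spectral hypothesis is made, and the linearization may have any number of internal modes: the nonlinear Fermi golden rule is proved, at all orders, for generic potentials. The metric graph is subject to one condition. It holds for all trees with at most one terminal edge, the line and the star graphs included, and for almost all edge lengths on a large class of graphs with cycles.
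\end{abstract}

\maketitle

\section{Introduction}

A metric graph is the simplest model of a branched waveguide, and the nonlinear Schr\"odinger equation (NLS) on such a structure has by now a large literature, most of it variational (see \cite{Noja,AST,CFN,DST}). In \cite{CFN}, Cacciapuoti, Finco and Noja treated a general \emph{starlike graph} $\GG$, that is, a compact core with some half-lines attached. They proved that a ground state of small mass exists, and is orbitally stable, when the linear problem has a ground state. Orbital stability does not say what becomes of a perturbation. One expects it to escape along the half-lines and to leave a ground state behind. This is \emph{asymptotic stability}, one of the open problems in the review \cite{Noja}. Here we prove it for generic potentials and at every mass.

The equation is
\begin{equation}\label{nls}
i\frac{d}{dt}\Psi=H_W\Psi-|\Psi|^{2\mu}\Psi,
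\end{equation}
where:
\begin{enumerate}[i)]
\item $\Psi(t)$ belongs to $H^1(\GG)$, so it is continuous at the vertices;
\item $H_W$ acts as $-\frac{d^2}{dx^2}+W$ on the edges, and at each vertex $v$ the sum of the outgoing derivatives equals $\alpha(v)\Psi(v)$.
\end{enumerate}
The flow preserves the mass $M[\Psi]=\|\Psi\|^2$ and the energy
\[
E_W[\Psi]=\|\Psi'\|^2+(\Psi,W\Psi)+\sum_v\alpha(v)|\Psi(v)|^2-\frac1{\mu+1}\|\Psi\|_{2\mu+2}^{2\mu+2}.
\]
We write $\en(W,m)$ for the infimum of $E_W$ on $\{M=m\}$, and a \emph{ground state} is a minimizer. The corresponding infimum on the line with no potential is $\en_\infty(m)=-c_\mu m^{(2+\mu)/(2-\mu)}$, with $c_\mu>0$. We denote by $|x|$ the distance from the core.

\begin{assumption}\label{a:graph}
The graph is connected, has finitely many edges, and at least one of them is a half-line. The strengths $\alpha(v)$ are arbitrary real numbers.
\end{assumption}

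\begin{assumption}\label{a:pot}
Fix $a_0>0$ and an integer $r\ge0$. The potential belongs to the Banach space $\WW$ of real functions which are $C^r$ on each closed edge and satisfy $e^{a_0|x|}W^{(j)}\to0$ at infinity for $j\le r$. The norm is $\max_{j\le r}\|e^{a_0|x|}W^{(j)}\|_\infty$.
\end{assumption}

The last assumption limits the trapping of fast waves in the core. For a vertex $v$ let $\XX_v$ be the space of real vectors $(s,(d_j)_j)$, where $j$ runs over the ends of finite edges at $v$, such that $\sum_jd_j=0$, and such that $s=0$ if a half-line starts at $v$. Put $c_j=s+id_j$ and $\XX=\prod_v\XX_v$. Given an angle $\theta_e$ for each finite edge $e$, whose ends we call $j$ and $j'$, set
\begin{equation}\label{Sigma}
\Sigma(\theta)=\min_{X\in\XX,\ |X|=1}\ \max_e\ \big|\overline{c_{j'}}-e^{-i\theta_e}c_j\big|
\end{equation}
(and $\Sigma=1$ if $\XX=\{0\}$). Let $\ell$ be the vector of the lengths of the finite edges. Then $\Sigma(k\ell)=0$ exactly when the Kirchhoff Laplacian has an eigenfunction of energy $k^2>0$ supported in the core.

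\begin{assumption}\label{a:trap}
$k\,\Sigma(k\ell)\to\infty$ as $k\to+\infty$.
\end{assumption}

Our main result is the following.

\begin{theorem}\label{t:main}
Let $1/2\le\mu<2$ and let Assumptions \ref{a:graph}, \ref{a:pot} and \ref{a:trap} hold.
\begin{enumerate}[i)]
\item For every $m>0$ there is an open and dense set $\WW_m\subset\WW$ with the following property. If $W\in\WW_m$ and a ground state of mass $m$ exists, then it is unique up to a phase, orbitally stable, and asymptotically stable. Namely, let $Q_{W,m}$ denote the positive ground state. There is $\de>0$ such that, for every solution of \eqref{nls} with $\|\Psi(0)-Q_{W,m}\|_{H^1}<\de$, there are $m_+>0$ and a real $C^1$ function $\vartheta$ for which
\begin{equation}\label{conv}
e^{-i\vartheta(t)}\Psi(t)\to Q_{W,m_+}\qquad\text{as }t\to+\infty,
\end{equation}
weakly in $H^1(\GG)$ and uniformly on bounded sets. Moreover $\dot\vartheta$ tends to the frequency of $Q_{W,m_+}$.
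\item For a residual set of $W\in\WW$, a ground state exists and has these properties for all $m$ in an open and dense subset of $\{m:\en(W,m)<\en_\infty(m)\}$.
\end{enumerate}
\end{theorem}

By orbital stability, $m_+$ is close to $m$ when $\de$ is small. If $\inf\sigma(H_W)=-E_0<0$, as in \cite{CFN}, then $\en(W,m)<-E_0m$, so the inequality in ii) holds for all small masses. At any given mass it holds if $W$ has a deep enough well.

Assumption \ref{a:trap} depends on the metric graph alone, and it can be checked from the topology. Let $\mathcal P$ be a nonempty set of finite edges. An \emph{exit} of $\mathcal P$ is a vertex which meets both an edge of $\mathcal P$ and an edge, finite or not, outside $\mathcal P$. We call $\mathcal P$ a \emph{pocket} if at least two ends of edges of $\mathcal P$ meet at each exit.

\begin{theorem}\label{t:graphs}
Assumption \ref{a:trap} holds:
\begin{enumerate}[i)]
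\item for all edge lengths, if $\GG$ is a tree with at most one vertex of degree one;
\item for almost all edge lengths, if $\GG$ has no vertex of degree two and every pocket has at least three exits.
\end{enumerate}
\end{theorem}

Case ii) contains the polygons with a half-line at each corner, and every simple $3$-connected core with half-lines at three or more vertices. On these graphs, for rationally independent lengths, the Kirchhoff Laplacian has resonances arbitrarily close to the real axis \cite{CT}. Assumption \ref{a:trap} fails if $\GG$ has a loop, or a cycle with commensurable edges, and we prove nothing for such graphs. The range $0<\mu<1/2$ is not covered either.

We now place the result in the literature. The only asymptotic stability theorem on a branched graph that we know of is due to Li and Zhao \cite{LZ}, for star graphs and special nonlinearities. Dispersive estimates, on which the classical method rests, are available for trees and for particular graphs with cycles \cite{BI,AAN}. On the line with a potential, small solutions are treated in \cite{Mi,CM19,CM24c} when there is one eigenvalue, and in \cite{CM21a} when there are several. Internal modes decay through the nonlinear Fermi golden rule \cite{Si,BP,SW}. In the general theorems \cite{BP,GS,Cu,CM21a,CM21b} this rule is a hypothesis, as are the spectral properties of the linearization, and it is expected to hold generically (see \cite{GS}). It has been verified at low orders in particular models \cite{Ma,CM24a,CM24b}, and for generic nonlinearities in the case of small Klein--Gordon waves \cite{BC}. To our knowledge Theorem \ref{t:main} is new even for $\GG=\R$.

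The proof has two independent parts. In the first one we show that a ground state which satisfies certain spectral conditions, and which we call \emph{regular}, is asymptotically stable. We use the refined profiles of Cuccagna and Maeda \cite{CM21a,CM21b} and, on the half-lines, the virial inequality of Kowalczyk, Martel and Mu\~noz \cite{KMM}. In \cite{CM24a,CM24c} the virial inequality is combined with Kato smoothing, and internal modes require a separate argument. We replace both by one stationary inequality, Lemma \ref{l:lin}, which says that the core and the internal modes can be observed from the half-lines. It is a resolvent test of the kind used in control theory \cite{BZ}. It tolerates trapping because the virial controls one derivative, and this derivative is the factor $k$ in Assumption \ref{a:trap}.

In the second part we show that regular ground states are dense. We take $Q^2$, instead of $W$, as the free parameter, and regard it as a control in the ordinary differential equations for the harmonics of the internal modes. If $W$ is nowhere $C^{r+1}$, these harmonics can be steered independently of each other (Lemma \ref{l:control}). The spectral conditions then follow by transversality, in the manner of \cite{Uh}, and the golden rule by a direct construction. Related uses of Lie brackets and generic controls are in \cite{So,RR}.

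Section \ref{s:pre} collects the facts we need on ground states and their linearization. Section \ref{s:hf} deals with high frequencies and proves Theorem \ref{t:graphs}. The refined profile is built in Section \ref{s:prof}, and the stability of regular ground states is proved in Section \ref{s:stab}. Their density is proved in Section \ref{s:gen}, and Theorem \ref{t:main} in Section \ref{s:main}.

We do not track the constants $C$. The notation $a\lesssim b$ means $a\le Cb$, and $a\asymp b$ means $a\lesssim b\lesssim a$.

\section{Preliminaries}\label{s:pre}

\subsection{Notation and well-posedness}
Each half-line is identified with $[0,\infty)$. We write $H^{-1}$ for the dual of $H^1=H^1(\GG)$. For $b\in\R$, the spaces $H^{\pm1}_b$ and $L^\infty_b$ consist of the $u$ such that $e^{b|x|}u$ lies in $H^{\pm1}$ or in $L^\infty$. We put $f(u)=|u|^{2\mu}u$. Since $\mu\ge1/2$, the real differential $f'$ is Lipschitz on bounded subsets of $\C$.

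We take the following from \cite{CFN}. For $\mu<2$ and data in $H^1$, equation \eqref{nls} has a unique solution in $C(\R,H^1)\cap C^1(\R,H^{-1})$, which conserves mass and energy. Sets on which $M$ and $E_W$ are bounded above are bounded in $H^1$.

\subsection{Transversality}
We use the Sard--Smale theorem in the following form \cite[Ch.~5]{He}.

\begin{proposition}\label{p:SS}
Let $F(u,h)$ be a $C^1$ map from an open subset of a product of two separable Banach spaces to a separable Banach space. Suppose that, at each zero of $F$, the differential $DF$ is onto and $D_uF$ is Fredholm of index at most $0$. Then, for a residual set of $h$, $D_uF$ is onto at every zero of $F(\cdot,h)$. For such $h$ the zeros are isolated if the index is $0$, and there are none if it is negative.
\end{proposition}

\subsection{Ground states}
Placing a soliton far out on a half-line gives $\en\le\en_\infty$. The function $\en$ is an infimum of continuous functions, so
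\[
\OO=\{(W,m):\en(W,m)<\en_\infty(m)\}
\]
is open. If $\Psi$ is a ground state, so is $Q=|\Psi|$, and
\begin{equation}\label{stat}
(H_W+\ome)Q=Q^{2\mu+1}
\end{equation}
with $\ome>0$, because $-\ome m<E_W[Q]<0$. By uniqueness for the Cauchy problem and the vertex conditions, $Q>0$ everywhere. Then $\Psi$ has constant phase. The next lemma is essentially contained in \cite{CFN}.

\begin{lemma}\label{l:comp}
Let $(W,m)\in\OO$, $M[\Psi_n]\to m$ and $E_W[\Psi_n]\to\en(W,m)$. Then a subsequence converges in $H^1$ to a ground state.
\end{lemma}

\begin{proof}
Let $\Psi$ be a weak limit and $m'\le m$ its mass. By the Brezis--Lieb lemma, $E_W[\Psi_n]=E_W[\Psi]+E_W[\Psi_n-\Psi]+o(1)$. Since $E_W[c\Psi]\le c^2E_W[\Psi]$ for $c\ge1$, we have $E_W[\Psi]\ge\frac{m'}m\en(W,m)$.

The difference $\Psi_n-\Psi$ tends to zero locally uniformly. Cutting it off near the core changes its mass by $o(1)$, raises its energy by at most $o(1)$, and leaves an element of $H^1(\R)$ on each half-line. As $\en_\infty(s)\ge\frac sm\en_\infty(m)$ for $s\le m$, we get
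\[
\en(W,m)\ge\tfrac{m'}m\,\en(W,m)+\big(1-\tfrac{m'}m\big)\en_\infty(m).
\]
Hence $m'=m$. So $\Psi_n\to\Psi$ in $L^2\cap L^\infty$, $\Psi$ is a minimizer, and $\|\Psi_n'\|\to\|\Psi'\|$.
\end{proof}

Set $L_+=H_W+\ome-(2\mu+1)Q^{2\mu}$ and $L_-=H_W+\ome-Q^{2\mu}$. Since $Q>0$, the operator $L_-$ is nonnegative and its kernel is spanned by $Q$. We call $Q$ \emph{nondegenerate} if the Fredholm operator of index zero
\begin{equation}\label{border}
H^1\times\R\ni(u,c)\mapsto\big(L_+u+cQ,\ (Q,u)\big)\in H^{-1}\times\R,
\end{equation}
acting on real functions, is invertible. In this case $L_+$, which is nonnegative on $Q^\perp$ by minimality, is strictly positive there. Let $\OO_1$ be the set of the pairs in $\OO$ whose positive ground state is unique and nondegenerate.

\begin{lemma}\label{l:uniq}
The set $\OO_1$ is open. On it the ground state $Q_{W,m}$ and its frequency $\ome_{W,m}$ are $C^1$ functions, and they form a locally unique solution of \eqref{stat} with mass $m$. For each $m$, the section $\{W:(W,m)\in\OO_1\}$ is dense in $\{W:(W,m)\in\OO\}$.
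\end{lemma}

\begin{proof}
If $(W_n,m_n)\to(W,m)\in\OO$, ground states for $(W_n,m_n)$ satisfy the hypotheses of Lemma \ref{l:comp}. Together with the implicit function theorem this gives the first two statements.

Fix $m$ and consider the map $((H_W+\ome)Q-f(Q),\|Q\|^2-m)$, with unknown $(Q,\ome)$, $\ome>0$, and parameter $W$. At a positive solution the range of its differential is closed, contains all $(VQ,0)$ with $V\in\WW$, and is not contained in $H^{-1}\times\{0\}$. So the differential is onto. Apply Proposition \ref{p:SS} on the open set where it is onto: for a dense set of $W$ all positive ground states are nondegenerate.

If in addition $(W,m)\in\OO$, they form a finite set $Q_1,\dots,Q_l$ by compactness, and the positive ground states of nearby potentials lie on the $C^1$ branches through them. Choose $V\in\WW$ such that the numbers $(Q_j,VQ_j)$ are distinct. They are the derivatives at $s=0$ of the energies of the branches for $W+sV$. So exactly one branch is minimal for small $s>0$.
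\end{proof}

\subsection{The linearized operator}\label{s:lin}
Let $(W,m)\in\OO_1$, $Q=Q_{W,m}$ and $\ome=\ome_{W,m}$. On pairs $\psi=(p,q)$ define
\[
\HH=H_W+\ome-Q^{2\mu}\begin{pmatrix}\mu+1&\mu\\ \mu&\mu+1\end{pmatrix},\qquad \sigma_1\psi=(q,p),\qquad\sigma_3\psi=(p,-q).
\]
The linearized flow is $i\sigma_3\dot\psi=\HH\psi$. The operator $\HH$ acts as $L_+$ on $p+q$ and as $L_-$ on $p-q$. The map $\sigma_1$ exchanges $\la$ and $-\la$ in
\begin{equation}\label{eig}
(\HH-\la\sigma_3)\psi=0 .
\end{equation}
By an \emph{$\dot H^1$ solution} of \eqref{eig}, or of its inhomogeneous version, we mean a solution which is locally $H^2$ on the edges, satisfies the vertex conditions, and has $\psi'\in L^2(\GG)$. We need three facts.

\smallskip\noindent(L1) Let $|\la|<\ome$ and $b^2<\ome-|\la|$. After conjugation by $e^{b|x|}$, the operator $\HH-\la\sigma_3:H^1_b\to H^{-1}_b$ is coercive plus compact, so it is Fredholm of index zero. Its cokernel is the kernel for $-b$, and the kernels are nested. Therefore the kernel does not depend on $b$. In particular $\dot H^1$ solutions of \eqref{eig} decay exponentially, and $Q\in H^1_b$ for $b<\sqrt\ome$. By the analytic Fredholm theorem, the eigenvalues of $\sigma_3\HH$ in $(-\ome,\ome)$ are isolated.

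\smallskip\noindent(L2) We have $L_+\partial_mQ=-(\partial_m\ome)Q$ and $(Q,\partial_mQ)=1/2$. So $(Q,-Q)$ and $(\partial_mQ,\partial_mQ)$ span an invariant plane on which $\sigma_3\HH$ is nilpotent and the form $(\sigma_3\cdot,\cdot)$ is nondegenerate. The plane contains $\ker\HH$, because \eqref{border} is injective. Hence $0$ has algebraic multiplicity two. If $\psi=(p,q)$ is an eigenfunction with $0<\la<\ome$, then $p+q\perp Q$, and so $\la(\sigma_3\psi,\psi)=(\HH\psi,\psi)>0$. Such an eigenvalue therefore has no Jordan block.

\smallskip\noindent(L3) Fix a point $x_0$ on a half-line $e$. For $\la\ge0$ let $S_e(\la)\subset\R^4$ be the space of Cauchy data at $x_0$ of the real solutions of \eqref{eig} on $[x_0,\infty)$ with $\psi'\in L^2$. The coefficients converge exponentially, so there is a basis of Jost solutions which behave like $e^{\pm x\sqrt{\ome-\la}}(1,0)$ and $e^{\pm x\sqrt{\ome+\la}}(0,1)$, with $1$ and $x$ in place of the first two exponentials if $\la=\ome$. Their standard construction by integral equations (see \cite[Sec.~5]{KS}) gives the following. The dimension of $S_e(\la)$ is $2$ for $\la\le\ome$. It is $1$ for $\la>\ome$, and then the solutions decay exponentially. The space $S_e(\la)$ is a smooth function of $\la\ne\ome$, and $\{(\la,X):X\in S_e(\la)\}$ is closed.

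\subsection{Regular ground states}
The first two conditions on $(W,m)\in\OO_1$ are the following.
\begin{enumerate}
\item[(R1)] For $\la\ge\ome$, equation \eqref{eig} has no nonzero $\dot H^1$ solution.
\item[(R2)] The eigenvalues $\la_1<\dots<\la_n$ of $\sigma_3\HH$ in $(0,\ome)$ are simple, and $\ome,\la_1,\dots,\la_n$ are rationally independent.
\end{enumerate}
The number $n\ge0$ is finite by (R1), (L1) and (L3). For $\ga\in\N^n$, where $0\in\N$, put $\la_\ga=\sum_j\ga_j\la_j$. Let $\NN=\{\ga:\la_\ga<\ome\}$, and let $\RR$ be the set of minimal elements of $\N^n\setminus\NN$ for the componentwise order. Both sets are finite, and
\begin{equation}\label{range}
|\ga|\ge2,\qquad\ome<\la_\ga<2\ome\qquad\text{for }\ga\in\RR .
\end{equation}
Let $\mathbf e_j$ be the unit multi-indices and let $\phi_{\mathbf e_j}$ be a real eigenfunction for $\la_j$. For $0\neq\ga\in\NN\cup\RR$ we define $G_\ga$ recursively as the coefficient of $z^\ga$ in the formal series
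\[
(U^{\mu+1}V^\mu,\,U^\mu V^{\mu+1}),\qquad (U,V)=(Q,Q)+\sum_{0<\beta<\ga}z^\beta\phi_\beta .
\]
Thus $G_{\mathbf e_j}=0$. For $\ga\in\NN$ with $|\ga|\ge2$, $\phi_\ga$ is the unique $H^1$ solution of
\begin{equation}\label{harm}
(\HH-\la_\ga\sigma_3)\phi_\ga=G_\ga .
\end{equation}
We check in Section \ref{s:prof} that each $G_\ga$ decays exponentially. The Fermi golden rule says that the first harmonics which reach the continuous spectrum do radiate.
\begin{enumerate}
\item[(R3)] For $\ga\in\RR$, equation \eqref{harm} has no $\dot H^1$ solution.
\end{enumerate}
We call $(W,m)\in\OO_1$ \emph{regular} if (R1), (R2) and (R3) hold.

\section{High frequencies}\label{s:hf}

Assumption \ref{a:trap} is used only through the next lemma.

\begin{lemma}\label{l:hf}
Let $k_n\to\infty$, and let $p_n$ be locally $H^2$ on the edges and satisfy the vertex conditions. Suppose that $p_n''+k_n^2p_n$ is bounded in $L^2_{loc}(\GG)$, and that $p_n'$ is bounded in $L^2(1,2)$ on each half-line. Then $p_n\to0$ uniformly on bounded sets.
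\end{lemma}

\begin{proof}
We may take $p_n$ real, and we drop $n$. The function $c=p+ip'/k$ solves
\begin{equation}\label{ceq}
c'=-ikc+\frac ik(p''+k^2p).
\end{equation}
Hence $c(x)=e^{-ikx}c(0)+O(1/k)$ on bounded parts of the edges. On a half-line $\|\Im c\|_{L^2(1,2)}=O(1/k)$, which forces $c(0)=O(1/k)$.

Let $K$ be the supremum of $|c|$ on the core. By the vertex conditions, the values of $p$ and of its outgoing derivatives divided by $k$, at the ends of the finite edges, are within $O((1+K)/k)$ of some $X\in\XX$. By \eqref{Sigma}, $\Sigma(k\ell)|X|\lesssim(1+K)/k$. So $K\lesssim|X|+(1+K)/k=o(1+K)$, and $K\to0$.
\end{proof}

For the rest of this section the hypotheses of Theorem \ref{t:graphs} replace Assumption \ref{a:trap}.

\begin{proof}[Proof of Theorem \ref{t:graphs} i)]
Suppose that $\Sigma(\theta)=0$, and let $X$ attain the minimum. Then $|c_j|=|c_{j'}|$ on every edge. The edges on which this number is not zero form a pocket: at an exit $s=0$, and $\sum d_j=0$ cannot have exactly one nonzero term. A pocket in a tree has at least two leaves. They are not exits, so they have degree one in $\GG$, against the hypothesis. Thus the continuous periodic function $\Sigma$ has a positive minimum.
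\end{proof}

For part ii) we need an estimate at a single vertex $v$. Let $D$ be the number of finite edges at $v$, let $0<\de<1$, and let $\de\le R_j\lesssim1$ for $1\le j\le D$. Put $R_v^+=\max R_j$. Put $R_v^-=\de$ if a half-line starts at $v$, and $R_v^-=\min R_j$ otherwise. For $t\in\R^D$ let
\[
g_v(t)=\operatorname{vol}\big\{X\in\XX_v:\ |c_j|+\de\asymp R_j,\ \ \big||c_j|-t_j\big|\lesssim\de\ \text{ for all }j\big\}.
\]

\begin{lemma}\label{l:vertex}
If the degree of $v$ is not two, then for every $\ve>0$
\[
\|g_v\|_{L^2}^2\le C_\ve\,\de^{2\dim\XX_v-\ve}\,\frac{R_v^-}{R_v^+}\prod_jR_j .
\]
\end{lemma}

\begin{proof}
We have $\|g_v\|^2\lesssim\de^D\mathcal V$, where $\mathcal V$ is the volume of the set of pairs $(X,X')$ with $|c_j|+\de\asymp R_j$ and $||c_j|-|c_j'||\lesssim\de$ for all $j$. If a half-line starts at $v$, then $\dim\XX_v=D-1$, $c_j=id_j$, and $\mathcal V\lesssim\de^{D-1}\prod R_j/R_v^+$, as required. If no half-line does and $D=1$, then $\mathcal V\lesssim\de R_1$, again as required.

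It remains to treat the case $\dim\XX_v=D\ge3$. Write $X-X'=(x_0,(x_j))$ and $X+X'=(y_0,(y_j))$. Then
\begin{equation}\label{bil}
|x_0y_0+x_jy_j|\lesssim\de R_j,\qquad\sum_{j\ge1}x_j=\sum_{j\ge1}y_j=0 .
\end{equation}
Replacing $X'$ by $-X'$, we may assume $\max_{j\ge1}|x_j|\ge\max_{j\ge1}|y_j|$. We may also relabel so that $|x_1|\ge\dots\ge|x_D|$. Then
\[
|x_D|/|x_1|\lesssim R_v^-/R_v^+ .
\]
Indeed $|x_D|\lesssim R_v^-$, and if $R_v^+/R_v^-$ is large then $|x_1|\ge\max|d_j|\gtrsim R_v^+$.

For fixed $x$, the system \eqref{bil} is linear in $y$, with determinant proportional to $x_0\Delta$, where $\Delta=x_1\cdots x_D\sum_{j\ge1}1/x_j$. So the admissible $y$ have volume at most
\[
C\min\Big(1,\frac{\de^D\prod R_j}{|x_0\Delta|}\Big)\lesssim\de^{D-2D\ve}\,|x_0\Delta|^{\ve-1}\prod R_j .
\]
The factor $|x_0|^{\ve-1}$ is integrable. To integrate $|\Delta|^{\ve-1}$ we use $x_2,\dots,x_D$ as coordinates and split into dyadic boxes $|x_j|\asymp a_j$, where necessarily $a_1\asymp a_2$. In a box, $|\Delta|\asymp a_1\cdots a_{D-1}|g|$ with $g=a_D\sum1/x_j$. We claim that
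\begin{equation}\label{sublevel}
\operatorname{vol}\{|g|\le\tau\}\lesssim\tau\log(2/\tau)\,a_2\cdots a_D,\qquad0<\tau\le1 .
\end{equation}

Put $u=1-|x_D|/|x_1|$. Then $|\partial g/\partial x_D|=a_D(x_D^{-2}-x_1^{-2})\gtrsim u/a_D$. In the region $u\asymp u_0$, the $x_D$-sections of $\{|g|\le\tau\}$ consist of boundedly many intervals, so their length is $O(\tau a_D/u_0)$. The variables $x_2,\dots,x_{D-1}$ satisfy $||x_j|-|x_2||\lesssim u_0a_1$, so they range over a set of volume $O(u_0^{D-3}a_2\cdots a_{D-1})$. If $D=3$, then $u\ge1/2$ and \eqref{sublevel} follows. If $D\ge4$, each dyadic $u_0\ge\tau$ contributes $O(\tau a_2\cdots a_D)$, and the same bound holds for the volume of the whole region $u\le\tau$. This proves \eqref{sublevel}.

Consequently the integral of $|\Delta|^{\ve-1}$ over the box is at most
\[
C(a_1\cdots a_{D-1})^{\ve-1}a_2\cdots a_D=C(a_D/a_1)^{1-\ve}(a_2\cdots a_D)^\ve .
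\]
The sum over the boxes is $O((R_v^-/R_v^+)^{1-\ve})$. Since $R_v^-/R_v^+\gtrsim\de$ and $\ve$ is arbitrary, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:graphs} ii)]
Let $B_\de$ be the subset $\{\Sigma\le\de\}$ of the torus. We first show that
\begin{equation}\label{Bdelta}
|B_\de|\le C_\ve\,\de^{5/2-\ve}.
\end{equation}
Let $\theta\in B_\de$ and let $X_0$ attain the minimum in \eqref{Sigma}. The inequalities $|\overline{c_{j'}}-e^{-i\theta_e}c_j|\lesssim\de$ hold on the $\de$-neighborhood of the segment $[X_0,2X_0]$, whose volume is $\asymp\de^{\dim\XX-1}$. For fixed $X$, they confine $\theta_e$ to a set of measure $O(\de/(|c_j|+\de))$, and they require $||c_j|-|c_{j'}||\lesssim\de$.

Split $\{|X|\asymp1\}$ according to the dyadic sizes $R_e\in2^{\N}\de$ of $|c_j|+\de$. The number of pieces is at most a power of $\log(1/\de)$. If $||c_j|-|c_{j'}||\lesssim\de$, the set of $t_e$ within $C\de$ of both numbers has length at least $\de$. So Fubini's theorem gives
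\[
\de^{\dim\XX-1}|B_\de|\lesssim\sum_{(R_e)}\prod_eR_e^{-1}\int\prod_vg_v\big((t_e)_{e\ni v}\big)\,dt .
\]
A loop is a pocket with one exit, so there are no loops, and each $t_e$ occurs in exactly two factors. The integral is therefore at most $\prod_v\|g_v\|_{L^2}$, by the Cauchy--Schwarz inequality in one variable after the other (a case of Finner's inequality \cite{Fi}). By Lemma \ref{l:vertex},
\begin{equation}\label{Bprod}
|B_\de|\le C_\ve\,\de^{1-\ve}\max_{(R_e)}\prod_v(R_v^-/R_v^+)^{1/2}.
\end{equation}

Give the half-lines the size $R_e=\de$, and note that $\max R_e\asymp1$. Let $t\in(\de,\max R_e)$ differ from every $R_e$ by a large fixed factor. Then $\{e:R_e>t\}$ is a pocket. Indeed, at an exit $|s|$ is much smaller than $t$, and $\sum d_j=0$ cannot have exactly one term much larger than all the others. Every exit $v$ satisfies $R_v^-<t<R_v^+$, and there are at least three exits. Integrating in $dt/t$ we obtain
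\[
\sum_v\log(R_v^+/R_v^-)\ge3\log(1/\de)-C .
\]
With \eqref{Bprod} this proves \eqref{Bdelta}.

Now let $\ell$ vary in a fixed cube. The function $\Sigma$ is Lipschitz. So if $\Sigma(k\ell)\le k^{-9/10}$ for some $k\in[n,n+1]$, then $k'\ell\in B_{Cn^{-9/10}}$ for one of the $n+1$ points $k'=n+l/n$, $0\le l\le n$. By \eqref{Bdelta} with $\ve=1/10$, the set of such $\ell$ has measure $O(n^{1-54/25})$, which is summable. By the Borel--Cantelli lemma, for almost every $\ell$ we have $k\Sigma(k\ell)\ge k^{1/10}$ for large $k$.
\end{proof}

\begin{remark}
Let the core be simple and $3$-connected, with half-lines at three or more vertices. A pocket with at most two exits is not a single edge, so it has a vertex which is not an exit. The exits would separate this vertex from some vertex with a half-line, which is impossible. This justifies the example given in the Introduction.
\end{remark}

\section{Refined profile}\label{s:prof}

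In this section and in the next one $(W_*,m_*)$ is a regular pair. Unless a dependence on $(W,m)$ is indicated, $Q$, $\ome$, $\HH$, $\la_j$, $\NN$, $\RR$ and $G_\ga=(G_\ga^1,G_\ga^2)$ refer to this pair. For $z\in\C^n$ put
\[
\rho(z)=\sum_{\ga\in\RR}|z^\ga| .
\]
We look for an approximate solution $e^{i\vartheta}\Phi(z)$ of \eqref{nls}, with $\dot\vartheta=\Omega$ and $\dot z_j=-i\Lambda_jz_j$. The expansion may have very high order, while $f$ is not smooth at the origin. For this reason the decay rates have to be followed closely. Condition (R3) is not used in this section.

\begin{proposition}\label{p:prof}
There is $b\in(0,a_0/3)$ such that, for $(W,m)$ near $(W_*,m_*)$, there are a polynomial $\Phi=\sum z^\beta\bar z^\ga\Phi_{\beta\ga}$ and real polynomials $\Omega,\Lambda_1,\dots,\Lambda_n$ in $|z_1|^2,\dots,|z_n|^2$ with the following properties.
\begin{enumerate}[i)]
\item All coefficients are $C^1$ in $(W,m)$, those of $\Phi$ with values in $H^1_{3b}$. Moreover $\Phi_{00}=Q_{W,m}$ and $\Omega(0)=\ome_{W,m}$. At $(W_*,m_*)$ we have $(\Phi_{\mathbf e_j0},\Phi_{0\mathbf e_j})=\phi_{\mathbf e_j}$ and $\Lambda_j(0)=\la_j$.
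\item The error $\mathcal E=(H_W+\Omega)\Phi-f(\Phi)-\sum_j\Lambda_j(z_j\partial_{z_j}-\bar z_j\partial_{\bar z_j})\Phi$ satisfies
\[
\Big|\mathcal E+\sum_{\ga\in\RR}(z^\ga G^1_\ga+\bar z^\ga G^2_\ga)\Big|\le o(1)\rho(z)e^{-3b|x|}
\]
as $(W,m,z)\to(W_*,m_*,0)$, and $G_\ga\in L^\infty_{3b}$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{The recursion.} We include in $\Phi$ the pairs with $\beta,\ga\in\NN$ and $\beta+\ga\in\NN\cup\RR$, with real coefficients. Write $\Omega=\sum\Omega_\ga|z^\ga|^2$ and $\Lambda_j=\sum\Lambda_{j\ga}|z^\ga|^2$. In this paragraph $Q$, $L_+$, $\HH$, $\la_j$ and $\phi_{\mathbf e_j}$ are those of $(W,m)$, and they give the terms of order zero and one.

We require that the coefficients of the included monomials in the formal expansion of $\mathcal E$ vanish, and we proceed by induction on $|\beta+\ga|$. The equation for $u=(\Phi_{\beta\ga},\Phi_{\ga\beta})$ is one of
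\begin{align*}
&(\HH-(\la_\beta-\la_\ga)\sigma_3)u=J &&\text{if }\beta-\ga\notin\{0,\pm\mathbf e_1,\dots,\pm\mathbf e_n\},\\
&(\HH-\la_j\sigma_3)u-\Lambda_{j\ga}\sigma_3\phi_{\mathbf e_j}=J,\quad(\sigma_3u,\phi_{\mathbf e_j})=0&&\text{if }\beta=\ga+\mathbf e_j,\\
&L_+\Phi_{\ga\ga}+\Omega_\ga Q=J,\quad(Q,\Phi_{\ga\ga})=0&&\text{if }\beta=\ga,
\end{align*}
where the orthogonality conditions are our choice. The source $J$ is a linear combination of terms of two kinds. The first kind is an earlier coefficient of $\Phi$ times an earlier coefficient of $\Omega$ or $\Lambda_j$. The second kind is a product
\begin{equation}\label{prod}
Q^{2\mu+1-l}\,\Phi_{\beta_1\ga_1}\cdots\Phi_{\beta_l\ga_l},\qquad l\ge2,
\end{equation}
whose indices $\beta_i+\ga_i$ are nonzero and add up to $\beta+\ga$. We have $|\la_\beta-\la_\ga|<\ome$. The three systems are invertible near $(W_*,m_*)$ by (R2), by (L2) and by nondegeneracy, respectively. By (L1) they are also invertible in the weighted spaces, for nonnegative exponents below $(\ome-|\la_\beta-\la_\ga|)^{1/2}$. The coefficients of $\Omega$ and $\Lambda_j$ which do not occur are set to zero.

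For $\ga=0$ the recursion is \eqref{harm}. The only monomials with $\beta+\ga\in\NN\cup\RR$ left in $\mathcal E$ are $z^\ga$ and $\bar z^\ga$ with $\ga\in\RR$. At $(W_*,m_*)$ their coefficients are $-G_\ga^1$ and $-G_\ga^2$.

\emph{Decay.} Put $\kappa=\sqrt\ome$. We say that a function depending on $(W,m)$ has \emph{rate} $c$ if, for each $c'<c$, it is a $C^1$ map into $L^\infty_{c'}$ on some neighborhood of $(W_*,m_*)$. Rates add under multiplication. By the implicit function theorem in the weighted spaces, $Q_{W,m}$ has rate $\kappa$ and $\phi_{\mathbf e_j}$ has rate $(\ome-\la_j)^{1/2}$. By the comparison principle, for every $\ve>0$ we have $Q_{W,m}\gtrsim e^{-(\kappa+\ve)|x|}$ near $(W_*,m_*)$. Therefore $Q_{W,m}^s$ has rate $s\kappa$ for every real $s$.

We claim that $\Phi_{\beta\ga}$ has rate $(\ome-\la_{\beta+\ga})/\kappa$ if $\beta+\ga\in\NN$, and some positive rate if $\beta+\ga\in\RR$. By induction, \eqref{prod} has rate $((2\mu+1)\ome-\la_{\beta+\ga})/\kappa$. This exceeds $(\ome-\la_{\beta+\ga})/\kappa$, and it is positive by \eqref{range}, since $\mu\ge1/2$. The terms of the first kind have both properties as well. For $\beta+\ga\in\NN$,
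\[
(\ome-|\la_\beta-\la_\ga|)^{1/2}\ge(\ome-\la_{\beta+\ga})^{1/2}\ge(\ome-\la_{\beta+\ga})/\kappa ,
\]
so inverting the system preserves the rate. This proves the claim, and for small $b$ it proves i) and the decay of $G_\ga$. If $n=0$, then $\mathcal E=0$ and we are done.

\emph{The remainder.} If $\beta+\ga\notin\NN\cup\RR$, then $|z^\beta\bar z^\ga|\lesssim|z|\rho(z)$. This disposes of the polynomial part of $\mathcal E$. Split $\Phi=\Phi^0+\Phi^1$, according to whether $\beta+\ga$ lies in $\NN$ or in $\RR$. Then $|\Phi^1|\lesssim\rho(z)e^{-3b|x|}$ and
\[
f(\Phi)=f(\Phi^0)+f'(Q_{W,m})\Phi^1+O(|z||\Phi^1|).
\]
Let $T$ be the part of the formal expansion of $f(\Phi^0)$ with $\beta+\ga\in\NN\cup\RR$. We have to bound $f(\Phi^0)-T$.

Let $d=\max_\RR\la_\ga$. By \eqref{range} we can choose $\ome'<\ome$ with $\ome'\ge\max_\NN\la_\ga$ and $2\ome'>d$. Choose $c>1/\kappa$ with $c\,\ome'<\kappa$, and put $\nu=\min(\la_1,2\ome'-d)$. Set
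\[
s=\max_j|z_j|^{1/\la_j},\qquad\tilde s=se^{c|x|},\qquad\tilde z_j=z_je^{c\la_j|x|},
\]
so that $|\tilde z_j|\le\tilde s^{\la_j}$. By the claim, $\Phi^0/Q_{W,m}-1$ is a polynomial in $\tilde z$ and its conjugate, without constant term, with uniformly bounded coefficients.

Where $\tilde s$ is smaller than a small constant $s_0$, we use that $f$ is real analytic near $1$:
\[
|f(\Phi^0)-T|\lesssim Q_{W,m}^{2\mu+1}|\tilde z|\rho(\tilde z)\lesssim Q_{W,m}^2\,\tilde s^{\nu}e^{cd|x|}\rho(z).
\]
Where $\tilde s\ge s_0$ we have $|\Phi^0|\lesssim Q_{W,m}\tilde s^{\ome'}$. Also $|f(\Phi^0)|\lesssim|\Phi^0|^2$, because $\Phi^0$ is bounded. Hence
\[
|f(\Phi^0)|+|T|\lesssim Q_{W,m}^2\,\tilde s^{2\ome'} .
\]
The set $\RR$ contains a multiple of each $\mathbf e_j$, so $s^d\le\rho(z)$ for $s\le1$. In both regions, therefore,
\[
|f(\Phi^0)-T|\lesssim s^\nu\rho(z)\,Q_{W,m}^2e^{2c\ome'|x|}.
\]
Since $c\,\ome'<\kappa$, this proves ii) for small $b$.
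\end{proof}

\section{Stability of regular ground states}\label{s:stab}

This section is devoted to the following statement.

\begin{theorem}\label{t:stab}
Let $(W_*,m_*)$ be regular. There is $\de>0$ such that, if
\[
\|W-W_*\|_\WW+\|\Psi(0)-Q\|_{H^1}<\de ,
\]
the solution of \eqref{nls} satisfies \eqref{conv} for some $\vartheta\in C^1$ and some $m_+$ with $(W,m_+)\in\OO_1$. Moreover $\dot\vartheta\to\ome_{W,m_+}$.
\end{theorem}

Fix a smooth nondecreasing $\chi$ with $\chi=0$ on $[0,1/2]$ and $\chi=1$ on $[1,\infty)$. For $A\ge2/b$ put $\zeta(x)=\chi(x)e^{-x/A}$ and
\[
X(\psi)^2=\sum_{\text{half-lines}}\int_0^\infty|(\zeta\psi)'|^2dx,\qquad Y(\psi)=\|e^{-b|x|}\psi\| .
\]
Since $\zeta\psi$ vanishes at $0$, on each half-line
\begin{equation}\label{tail}
|\psi(x)|\le\sqrt x\,e^{x/A}X(\psi),\qquad x\ge1 .
\end{equation}

Let $\TT$ be the complex span of $(Q,-Q)$, $(\partial_mQ,\partial_mQ)$, the $\phi_{\mathbf e_j}$ and the $\sigma_1\phi_{\mathbf e_j}$. It is invariant under $\sigma_3\HH$, with eigenvalues $0$ and $\pm\la_j$. By (L2), the form $(\sigma_3\cdot,\cdot)$ is nondegenerate on it. For $\iota=(\ga,\pm)\in\RR\times\{+,-\}$ put $\tau_\iota=\pm\la_\ga$, $G_{(\ga,+)}=G_\ga$ and $G_{(\ga,-)}=\sigma_1G_\ga$. By (R2) the $\tau_\iota$ are distinct.

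\begin{lemma}[Observability from the half-lines]\label{l:lin}
For every $\ve>0$ there is $A\ge2/b$ with the following property. Let $\la\in\R$, $y_\iota\in\C$, $\Xi\in\TT$, and let $\psi\in H^1(\GG,\C^2)$ be orthogonal to $\sigma_3\TT$. Suppose that
\[
F=(\HH-\la\sigma_3)\psi-\sum_\iota y_\iota G_\iota-\sigma_3\Xi
\]
belongs to $L^2$. Then
\[
Y(\psi)+|y|\le\ve X(\psi)+A\Big(\|e^{-2|x|/A}F\|+\sum_\iota|(\la-\tau_\iota)y_\iota|\Big).
\]
\end{lemma}

\begin{proof}
Otherwise there is a sequence, whose index we omit, along which $A\to\infty$, $Y(\psi)+|y|=1$, $X(\psi)\le1/\ve$, and the last bracket tends to zero. By invariance of $\TT$, the function $(\HH-\la\sigma_3)\psi$ is orthogonal to $\TT$. Pairing $F$ with $\TT$ thus gives
\begin{equation}\label{Xi}
|\Xi|\lesssim|y|+o(1).
\end{equation}
By \eqref{tail}, the contribution of $\{|x|>R\}$ to $Y(\psi)$ is uniformly small for large $R$.

Suppose that $\la\to+\infty$ along a subsequence. Then $y\to0$. With $\psi=(p,q)$, the quantities $Y((H_{W_*}+\ome+\la)q)$ and $Y((H_{W_*}+\ome-\la)p)$ are bounded. Testing the first expression with $e^{-2b|x|}q$ gives $Y(q)\to0$. Lemma \ref{l:hf}, with $k^2=\la-\ome$, gives $Y(p)\to0$. This contradicts the normalization. The case $\la\to-\infty$ is symmetric.

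We may therefore assume that $\la$, $y$ and $\Xi$ converge. By the equation, $\psi$ is bounded in $H^2$ on bounded parts of the edges, so we may assume that it converges there in $C^1$. We denote the limits by the same letters. They satisfy $Y(\psi)+|y|=1$, $\psi\perp\sigma_3\TT$, and
\[
(\HH-\la\sigma_3)\psi=\sum_\iota y_\iota G_\iota+\sigma_3\Xi,\qquad(\la-\tau_\iota)y_\iota=0 .
\]
Moreover $\psi'\in L^2$, by Fatou's lemma and because $A\to\infty$.

If $y\ne0$, exactly one $y_\iota$ is nonzero, and $\la=\tau_\iota$. Since $|\la|>\ome$, we can write $\Xi=(\sigma_3\HH-\la)\Xi_1$ with $\Xi_1\in\TT$. Then $(\psi-\Xi_1)/y_\iota$ is an $\dot H^1$ solution with source $G_\iota$, against (R3).

If $y=0$, then $\Xi=0$ by \eqref{Xi}. By (R1), (L1) and (L2), $\psi\in\TT$. Being orthogonal to $\sigma_3\TT$, it vanishes. This contradicts the normalization.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:stab}]
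Below, $o(1)$ denotes quantities which tend to zero with $\de$, uniformly in $t\in\R$. The constants $C$ do not depend on $A$, $\de$ or time, and $C_A$ may depend on $A$.

\emph{Step 1. Modulation.} By the conservation laws, $M[\Psi(t)]=m_*+o(1)$ and $E_{W_*}[\Psi(t)]=\en(W_*,m_*)+o(1)$. By Lemma \ref{l:comp}, the $H^1$ distance of $\Psi(t)$ from $\{e^{i\theta}Q\}$ is $o(1)$. This is the argument of \cite{CL}. Write $\vec u=(u,\bar u)$. Since $(\sigma_3\cdot,\cdot)$ is nondegenerate on $\TT$, the implicit function theorem gives $C^1$ functions $\vartheta(t)$, $m(t)$, $z(t)$ such that
\[
\Psi=e^{i\vartheta}\big(\Phi(W,m,z)+\eta\big),\qquad\vec\eta\perp\sigma_3\TT,\qquad|m-m_*|+|z|+\|\eta\|_{H^1}=o(1).
\]
We abbreviate $X=X(\eta)$, $Y=Y(\eta)$, $\rho=\rho(z)$, and $\Lambda z=(\Lambda_jz_j)_j$. The equation becomes
\begin{equation}\label{eta}
\begin{aligned}
i\dot\eta&=(H_W+\dot\vartheta)\eta-f(\Phi+\eta)+f(\Phi)+\mathcal E-i\mathcal M,\\
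\mathcal M&=i(\dot\vartheta-\Omega)\Phi+\dot m\,\partial_m\Phi+D_z\Phi\,(\dot z+i\Lambda z).
\end{aligned}
\end{equation}
At $(W_*,m_*,0)$, the vectors $\vec{\mathcal M}$ fill the real space $\{\vec u\in\TT\}$. Take the real inner product of \eqref{eta} with the functions $u$ such that $\vec u\in\TT$. The left side vanishes, and nondegeneracy gives
\begin{equation}\label{mod}
|\dot\vartheta-\Omega|+|\dot m|+|\dot z+i\Lambda z|\le C(Y+\rho).
\end{equation}
Since $f'$ is locally Lipschitz, $|f(\Phi+\eta)-f(\Phi)-f(\eta)|\le C|\Phi||\eta|$. Denoting by $H_0$ the operator with zero potential, we can therefore write \eqref{eta} as
\begin{equation}\label{eta1}
i\dot\eta=(H_0+\dot\vartheta)\eta-f(\eta)+g,\qquad\|e^{2b|x|}g\|\le C(Y+\rho).
\end{equation}

\emph{Step 2. Virial inequality.} We follow \cite{KMM}. Let $Z(x)=\int_0^x\zeta^2$ and $\mathcal I=\Im\int Z\bar\eta\eta'$, where integrals are summed over the half-lines. Then $|\mathcal I|\le C_A$. The weight vanishes near the vertices, so there are no boundary terms. Equation \eqref{eta1} gives, after the usual mollification in $x$,
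\[
\dot{\mathcal I}=2X^2+\int(\zeta\zeta''-\zeta'^2)|\eta|^2-\frac{\mu}{\mu+1}\int\zeta^2|\eta|^{2\mu+2}+\Re\int g\,(2Z\bar\eta'+\zeta^2\bar\eta).
\]
The function $\zeta\zeta''-\zeta'^2$ is bounded and vanishes for $x\ge1$, so the second term is $O(Y^2)$. From $Z\le x\chi^2$ we get $Z|\eta'|\le xe^{x/A}(|(\zeta\eta)'|+C|\eta|)$. So the last term is at most $C(Y+\rho)(X+Y)$ in absolute value.

In the third term, the interval $(0,1)$ contributes $O(Y^2)$. For the remaining part $K$, an integration by parts gives
\[
K=\int_1^\infty e^{2\mu x/A}|\zeta\eta|^{2\mu+2}\le CA\int_1^\infty\zeta|\eta|^{2\mu+1}|(\zeta\eta)'|\le CA\|\eta\|_\infty^\mu K^{1/2}X .
\]
Thus $K\le A^2o(1)X^2$. If $\de$ is small in terms of $A$, then $\dot{\mathcal I}\ge X^2-C(Y^2+\rho^2)$. Hence, for all $T>0$,
\begin{equation}\label{vir}
\int_0^TX^2\,dt\le C\int_0^T(Y^2+\rho^2)\,dt+C_A .
\end{equation}

\emph{Step 3. The local norm and the internal modes.} Put $y_{(\ga,+)}=z^\ga$ and $y_{(\ga,-)}=\bar z^\ga$. By Proposition \ref{p:prof} and \eqref{mod}, equation \eqref{eta} also reads
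\[
i\sigma_3\frac{d}{dt}\vec\eta=\HH\vec\eta-\sum_\iota y_\iota G_\iota-\sigma_3\Xi+F,\qquad|F|\le o(1)\big(|\eta|+(Y+\rho)e^{-3b|x|}\big),
\]
with $\Xi(t)\in\TT$. By \eqref{tail}, $\|e^{-2|x|/A}F\|\le C_Ao(1)(X+Y+\rho)$. Since $|\ga|\ge2$ on $\RR$, \eqref{mod} also gives $|i\dot y_\iota-\tau_\iota y_\iota|\le o(1)(Y+\rho)$.

Multiply $\vec\eta$, $y$ and $\Xi$ by a smooth cutoff in time, equal to $1$ on $[0,T]$, supported in $[-1,T+1]$, and with derivative bounded independently of $T$. Take the Fourier transform in time, apply Lemma \ref{l:lin} at each frequency $\la$, square, and integrate. All the seminorms involved are Hilbertian, so Plancherel's theorem applies. The two intervals of length one contribute a bounded amount. We obtain
\[
\int_0^T(Y^2+\rho^2)\,dt\le C\ve^2\int_0^TX^2\,dt+C_Ao(1)\int_0^T(X^2+Y^2+\rho^2)\,dt+C_A .
\]
Now fix $\ve$ small, then $A$ as in Lemma \ref{l:lin}, then $\de$ small. Combining with \eqref{vir} and letting $T\to\infty$, we get
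\begin{equation}\label{L2}
\int_0^\infty(X^2+Y^2+\rho^2)\,dt<\infty .
\end{equation}

\emph{Step 4. Convergence.} The function $\eta$ is bounded in $H^1$ and Lipschitz in time with values in $H^{-1}$, and $\dot z$ is bounded. So $Y$ and $\rho$ are uniformly continuous, and by \eqref{L2} they tend to zero. Hence $z\to0$, and $\eta\to0$ weakly in $H^1$ and locally uniformly. By \eqref{eta1},
\[
\Big|\frac d{dt}\|\eta\|^2\Big|\le2|(g,\eta)|\le C(Y+\rho)Y ,
\]
which is integrable. So $\|\eta\|^2$ has a limit. Since $M[\Psi]-m(t)-\|\eta(t)\|^2\to0$, the function $m(t)$ has a limit $m_+$. This gives \eqref{conv}, and \eqref{mod} gives the limit of $\dot\vartheta$.
\end{proof}

\section{Genericity analysis}\label{s:gen}

We now prove that the hypotheses of Theorem \ref{t:stab} hold densely, at fixed mass.

\begin{theorem}\label{t:gen}
If $(W,m)\in\OO_1$, there are potentials $W'$ arbitrarily close to $W$ in $\WW$ such that $(W',m)$ is regular.
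\end{theorem}

\subsection{The perturbations}
Choose a compact interval $I_e$ in the interior of each edge, half-lines included. Since $\OO_1$ is open, we may assume that $W$ is not $C^{r+1}$ on any subinterval of the $I_e$. Let $Q=Q_{W,m}$ and $w=Q^2$. By \eqref{stat}, $w$ is $C^{r+2}$ on $I_e$ and is not $C^{r+3}$ on any subinterval. We call a positive function with these two properties \emph{rough}.

Let $\mathfrak h$ be the Banach space of real $C^{r+3}$ functions supported in $\bigcup I_e$, with zero integral on each $I_e$. For small $h\in\mathfrak h$ put
\[
Q_h=(w+h)^{1/2},\qquad W_h=Q_h''/Q_h+Q_h^{2\mu}-\ome .
\]
Then $Q_h$ has mass $m$ and solves \eqref{stat} with potential $W_h$ and the same $\ome$. Moreover $W_h\to W$ in $\WW$ as $h\to0$. By Lemma \ref{l:uniq}, $(W_h,m)\in\OO_1$ and $Q_h$ is its ground state. The function $w+h$ is rough, and nothing changes outside the intervals $I_e$.

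\begin{lemma}\label{l:sep}
Let $w$ be rough on an interval, let $c_1,c_2,c_3\in C^{r+3}$, and let $\nu_1,\nu_2,\nu_3$ be distinct real numbers. If $\sum_lc_lw^{\nu_l}\equiv0$, then all the $c_l$ vanish identically.
\end{lemma}

\begin{proof}
Put $g_k=\sum_l\nu_l^kc_lw^{\nu_l}$, so that $g_0\equiv0$. If $g_k\equiv0$, differentiation gives
\[
g_{k+1}w'=-w\sum_l\nu_l^kc_l'w^{\nu_l}.
\]
On an interval where $g_{k+1}\ne0$ this implies $w'\in C^{r+2}$, which is excluded. So $g_0=g_1=g_2=0$, and the Vandermonde matrix of the $\nu_l$ is invertible.
\end{proof}

\subsection{Controllability of the harmonics}
In the next lemma $n\ge1$ and $\la_1,\dots,\la_n>0$ are arbitrary. The set $\mathcal J\subset\N^n\setminus\{0\}$ is finite, contains the $\mathbf e_j$, and contains every $\beta$ with $0<\beta<\ga$ for some $\ga\in\mathcal J$. We assume that the numbers $\la_\ga$, $\ga\in\mathcal J$, are distinct. We read \eqref{harm}, for $\ga\in\mathcal J$, as a system of ordinary differential equations on one interval $I_e=[x_-,x_+]$.

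\begin{lemma}\label{l:control}
Let $(\phi_\ga)_{\ga\in\mathcal J}$ be a real solution on $I_e$ such that no $\phi_{\mathbf e_j}$ vanishes identically. For small $h\in\mathfrak h$ supported in $I_e$, solve the system for $(W_h,Q_h)$ with the same Cauchy data at $x_-$. Then the map which sends $h$ to the Cauchy data at $x_+$, in $\R^{4|\mathcal J|}$, has surjective differential at $h=0$.
\end{lemma}

\begin{proof}
Write $\phi_\ga=Q\,(\xi_{(\ga,+)},\xi_{(\ga,-)})$. For $\iota=(\ga,\pm)$ put $\pi_\iota=w\xi_\iota'$ and $\tau_\iota=\pm\la_\ga$. By \eqref{stat}, $Q(H_W+\ome)(Q\xi)=-(w\xi')'+w^{\mu+1}\xi$. So the system for $u=(\xi,\pi)$ is
\begin{equation}\label{ctrl}
u'=w^{-1}F_1(u)+wF_2(u)+w^{\mu+1}F_3(u),
\end{equation}
with the polynomial vector fields
\[
F_1=\sum_\iota\pi_\iota\partial_{\xi_\iota},\qquad F_2=-\sum_\iota\tau_\iota\xi_\iota\partial_{\pi_\iota},\qquad F_3=\sum_\iota N_\iota(\xi)\partial_{\pi_\iota}.
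\]
Here $N_{(\ga,\pm)}$ is the coefficient of $z^\ga$ in $U_\pm-U_\pm^{\mu+1}U_\mp^\mu$, where $U_\pm=1+\sum_\beta z^\beta\xi_{(\beta,\pm)}$. The perturbation replaces $w$ by $w+h$ in \eqref{ctrl}. Note that $u\in C^{r+3}$.

\emph{The Lie algebra.} Put $D_\iota=\xi_\iota\partial_{\xi_\iota}-\pi_\iota\partial_{\pi_\iota}$. Then $[F_1,F_2]=\sum\tau_\iota D_\iota$. The bracket with this field multiplies $\pi_\iota\partial_{\xi_\iota}$ by $-2\tau_\iota$ and $\xi_\iota\partial_{\pi_\iota}$ by $2\tau_\iota$. The $\tau_\iota$ are distinct and nonzero. So the Lie algebra $\mathfrak g$ generated by $F_1$ and $F_2$ is spanned by all the $\pi_\iota\partial_{\xi_\iota}$, $\xi_\iota\partial_{\pi_\iota}$ and $D_\iota$. It is a direct sum of copies of $\mathfrak{sl}_2$, one for each $\iota$.

\emph{No $\xi_\iota$ vanishes on a subinterval.} Given a subinterval, consider the polynomials $P$ such that $P(u(x))=0$ on it. Differentiating in $x$ and using Lemma \ref{l:sep}, we see that this space is invariant under $F_1$ and $F_2$, hence under $\mathfrak g$. The monomials in $\xi$ are joint eigenvectors of the $D_\iota$ with distinct weights. So if the space contains a polynomial in $\xi$, it contains each of its monomials.

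Suppose that $\xi_\iota=0$ on the subinterval, with $\iota=(\ga,\pm)$. Then $\pi_\iota=0$ and $N_\iota(\xi)=0$ there, by \eqref{ctrl}. If $\ga=\mathbf e_j$, then $N_\iota=-\mu(\xi_{(\ga,+)}+\xi_{(\ga,-)})$. So $\phi_{\mathbf e_j}$ vanishes on the subinterval, and hence on $I_e$, which is excluded. If $\ga=\beta+\beta'$ with $\beta,\beta'\neq0$, then $N_\iota$ contains the monomial $\xi_{(\beta,\pm)}\xi_{(\beta',\pm)}$, with coefficient $-\mu(\mu+1)$ or half of it. One of the two factors then vanishes on a smaller interval, and we conclude by induction on $|\ga|$.

\emph{Surjectivity.} If the differential is not onto, there is a nonzero solution $\varpi\in C^{r+3}$ of the adjoint of the linearization of \eqref{ctrl} such that
\[
\int_{I_e}h\,\varpi\cdot\big(-w^{-2}F_1+F_2+(\mu+1)w^\mu F_3\big)(u)\,dx=0
\]
for all $h$ with zero integral. So the factor multiplying $h$ is constant. By Lemma \ref{l:sep}, $\varpi\cdot F_1(u)\equiv0$.

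Let $\mathfrak a$ be the space of polynomial vector fields $F$ with $\varpi\cdot F(u)\equiv0$. Since
\[
\frac d{dx}\,\varpi\cdot F(u)=\varpi\cdot\big(w^{-1}[F_1,F]+w[F_2,F]+w^{\mu+1}[F_3,F]\big)(u),
\]
Lemma \ref{l:sep} shows that $\mathfrak a$ is stable under brackets with $F_1$ and $F_2$, hence with $\mathfrak g$. It contains $F_1$, which has a nonzero component in each simple summand of $\mathfrak g$. Therefore $\mathfrak g\subset\mathfrak a$. By the previous step there is a point at which all the $\xi_\iota$ are nonzero. There the fields $\xi_\iota\partial_{\pi_\iota}$ and $D_\iota$ span $\R^{4|\mathcal J|}$, so $\varpi$ vanishes at that point. This is a contradiction.
\end{proof}

Since $w+h$ is rough, the lemma applies equally at every small $h$.

\subsection{Proof of Theorem \ref{t:gen}}
\emph{Step 1. For a residual set of small $h$, conditions (R1) and (R2) hold and no $\phi_{\mathbf e_j}$ vanishes identically on an edge.}

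Fix a nonempty set $\mathcal F$ of edges, made of $n_1$ finite edges and $n_2$ half-lines. Let $n_3$ be the number of vertices which meet both $\mathcal F$ and its complement. We describe the real $\dot H^1$ solutions of \eqref{eig}, with $\la>0$, which are nontrivial exactly on the edges of $\mathcal F$.

Consider the Cauchy data, at the $2n_1+n_2$ ends of these edges, which satisfy the vertex conditions when extended by zero. For each of the two components, a vertex with $D$ such ends contributes $D$ dimensions, or $D-1$ if it meets the complement. So these data form a space of dimension $4n_1+2n_2-2n_3$. The unknown is a point on the unit sphere of this space, whose datum at the initial end of each edge of $\mathcal F$ is nonzero. In the ranges $0<\la<\ome$ and $\la>\ome$ we take $\la$ as a further unknown.

A finite edge imposes four equations: the transfer matrix must send the initial datum to the final one. On a half-line, the datum transferred to the right end of $I_e$ must lie in $S_e(\la)$, which does not depend on $h$. By (L3) this amounts, locally in $\la$, to two smooth equations if $\la\le\ome$ and to three if $\la>\ome$. By Lemma \ref{l:control} with $n=1$ and $\mathcal J=\{\mathbf e_1\}$, applied on each edge, the differential of the system with respect to $h$ is onto. The number of unknowns minus the number of equations is
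\[
-2n_3\quad(0<\la<\ome),\qquad-2n_3-1\quad(\la=\ome),\qquad-2n_3-n_2\quad(\la>\ome).
\]
If $n_3=0$, then $\mathcal F$ contains all the edges, because $\GG$ is connected, and so $n_2\ge1$.

We apply Proposition \ref{p:SS} in countably many charts. For a residual set of $h$, condition (R1) holds, the eigenfunctions with $0<\la<\ome$ are nontrivial on every edge, and they are isolated on the sphere. In particular these eigenvalues are simple.

Next fix $l\ge1$ and integers $k_0,\dots,k_l$, with $k_1,\dots,k_l\neq0$. Take $l$ copies of the above system, with $\mathcal F$ the set of all edges, and with distinct $\la_1,\dots,\la_l\in(0,\ome)$ subject to $k_0\ome+\sum k_j\la_j=0$. The index is now $-1$. The differential in $h$ is onto, by Lemma \ref{l:control} with $\mathcal J=\{\mathbf e_1,\dots,\mathbf e_l\}$. So there are no solutions for a residual set of $h$. There are countably many such relations, and (R2) follows.

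We fix one of these $h$, as small as we wish, and rename $(W_h,Q_h)$ as $(W,Q)$.

\emph{Step 2. The golden rule.} If $n=0$ there is nothing left to prove. Otherwise choose a half-line, with its interval $I=[x_-,x_+]$. For $\ga\in\RR$, let $\mathcal A_\ga^-\subset\R^4$ be the set of Cauchy data at $x_-$ of the real $\dot H^1$ solutions of \eqref{harm} on $\GG\setminus(x_-,\infty)$. Let $\mathcal A_\ga^+$ be the set of data at $x_+$ of such solutions on $[x_+,\infty)$. These sets are empty or affine. They are parallel to the spaces $V_\ga^\pm$ defined in the same way by the homogeneous equation.

By (L3), $\dim V_\ga^+=1$. The Wronskian $\psi'\cdot\tilde\psi-\psi\cdot\tilde\psi'$ of two homogeneous solutions on $\GG\setminus(x_-,\infty)$ is constant along the edges, adds up to zero at each vertex, and vanishes on the other half-lines. So it vanishes at $x_-$. Thus $V_\ga^-$ is isotropic for a symplectic form, and $\dim V_\ga^-\le2$. Let $T_\ga$ be the transfer matrix across $I$. By (R1) the sum $T_\ga V_\ga^-+V_\ga^+$ is direct. Its dimension is at most three, so we can choose $J_\ga\in\R^4$ outside it.

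Let $\RR'$ be the set of $\ga\in\RR$ for which (R3) fails, and for each of them choose a real $\dot H^1$ solution $\phi_\ga$. Apply Lemma \ref{l:control} with $\mathcal J=(\NN\setminus\{0\})\cup\RR'$, and then the submersion theorem. For small $s\ne0$ we obtain $h=h(s)$, supported in $I$ and tending to zero with $s$, such that at $x_+$
\begin{enumerate}[a)]
\item the data of $\phi_\ga$ are unchanged for $0\ne\ga\in\NN$;
\item the data of $\phi_\ga$ are shifted by $sJ_\ga$ for $\ga\in\RR'$.
\end{enumerate}
By a), the functions $\phi_\ga$ with $\ga\in\NN$, modified only inside $I$, solve \eqref{harm} on the whole graph for the potential $W_h$. In particular $\la_1,\dots,\la_n$ are still eigenvalues. For $\ga\in\RR$ the source $G_\ga$ does not change outside $I$, and so $\mathcal A_\ga^\pm$ do not change.

Let $\Theta_{\ga,h}$ be the affine map which transfers data across $I$ for the perturbed equation \eqref{harm}, and let $T_{\ga,h}$ be its linear part. They converge to $\Theta_{\ga,0}$ and $T_\ga$ as $s\to0$. If one of $\mathcal A_\ga^\pm$ is empty, there is no $\dot H^1$ solution. Otherwise fix $X^\pm\in\mathcal A_\ga^\pm$. An $\dot H^1$ solution exists if and only if
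\begin{equation}\label{match}
\Theta_{\ga,h}X^--X^+\in T_{\ga,h}V_\ga^-+V_\ga^+ .
\end{equation}
The space on the right converges to $T_\ga V_\ga^-+V_\ga^+$, because this sum is direct. If $\ga\notin\RR'$, then \eqref{match} is false at $h=0$, and so it is false for small $s$. If $\ga\in\RR'$, take for $X^\pm$ the data of $\phi_\ga$. By b) the left side is $sJ_\ga$, so \eqref{match} is false for small $s\neq0$. Hence \eqref{harm} has no $\dot H^1$ solution for any $\ga\in\RR$.

\emph{Step 3. Conditions (R1) and (R2) persist.} Consider a sequence $s\to0$, with nonzero $\dot H^1$ solutions $\psi=(p,q)$ of \eqref{eig} for $W_{h(s)}$, at values $\la\ge0$.

Suppose that $\la\to\infty$. The solutions decay exponentially, and we normalize $\|\psi\|_\infty=1$. Then $(H_{W_h}+\ome+\la)q$ is bounded in $L^2$, so $q\to0$ in $H^1$. With $k^2=\la-\ome$, we have $|p''+k^2p|\le Ce^{-c|x|}$ for some $c>0$. Integrating \eqref{ceq} from infinity gives $|p|+|p'|/k=O(1/k)$ on the half-lines. By Lemma \ref{l:hf}, $p\to0$ uniformly on the core too. This is a contradiction.

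So $\la$ is bounded. We normalize the Cauchy data and use (L3): every limit point of $\la$ carries a nonzero $\dot H^1$ solution for $W$, and so it is one of $0,\la_1,\dots,\la_n$. These are isolated eigenvalues of $\sigma_3\HH$, of algebraic multiplicities $2,1,\dots,1$. The total multiplicity near each of them is stable under small bounded perturbations. For $W_{h(s)}$ it is already used up by $0$, in view of (L2), and by $\la_1,\dots,\la_n$, in view of Step 2.

Therefore (R1) and (R2) hold for small $s$, with the same $\la_j$ and the same sets $\NN$ and $\RR$. By Step 2, $(W_{h(s)},m)$ is regular for small $s\neq0$. \qed

\section{Main theorem}\label{s:main}

\begin{proof}[Proof of Theorem \ref{t:main}]
Let $(W_*,m_*)$ be regular, with $\de$ as in Theorem \ref{t:stab}. By Lemma \ref{l:uniq} it has an open neighborhood in $\OO_1$ on which
\[
\|W-W_*\|_\WW+\|Q_{W,m}-Q_{W_*,m_*}\|_{H^1}<\de/2 .
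\]
For $(W,m)$ in this neighborhood the ground state is unique up to a phase. It is orbitally stable, by Lemma \ref{l:comp} and the conservation laws. It is asymptotically stable, because Theorem \ref{t:stab} applies to all data within $\de/2$ of $Q_{W,m}$. Let $\mathcal U$ be the union of these neighborhoods over all regular pairs.

Fix $m$, and let $\mathcal U_m$ and $\OO_m$ denote the sections of $\mathcal U$ and $\OO$ at the mass $m$. By Lemma \ref{l:uniq} and Theorem \ref{t:gen}, $\mathcal U_m$ is dense in $\OO_m$. So
\[
\WW_m=\mathcal U_m\cup\big(\WW\setminus\overline{\OO_m}\big)
\]
is open and dense in $\WW$. Suppose that $W\in\WW_m$ has a ground state $Q>0$ of mass $m$. For $0\le V\in\WW$, $V\ne0$, and $s>0$,
\[
\en(W-sV,m)\le E_W[Q]-s(Q,VQ)<\en_\infty(m).
\]
Hence $W\in\overline{\OO_m}$, and therefore $W\in\mathcal U_m$. This proves i).

For ii), let $W$ belong to $\WW_m$ for all rational $m>0$. Such $W$ form a residual set. If $m$ is rational and $(W,m)\in\OO$, a ground state exists by Lemma \ref{l:comp}, and so $(W,m)\in\mathcal U$. Thus the open set $\{m:(W,m)\in\mathcal U\}$ is dense in the open set $\{m:(W,m)\in\OO\}$.
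\end{proof}

\end{document}
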